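\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\numberwithin{equation}{subsection}

\newcommand{\ca}{\mathcal{A}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\red}{\mathrm{red}}
\newcommand{\shHom}{\underline{\operatorname{Hom}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
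\DeclareMathOperator{\fib}{fib}

\begin{document}

\title{Azumaya algebras on infinitesimal thickenings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction.}

In this paper we show that infinitesimal thickenings of
quasi-projective schemes have enough vector bundles and enough Azumaya
algebras.

The Morita classes of Azumaya algebras on a quasi-compact scheme $X$
form a subgroup $\Br(X)$ of the torsion part $\Br'(X)$ of
$H^2_{\mathrm{\acute{e}t}}(X,\Gm)$. Grothendieck \cite{Gro} asked
whether $\Br(X)=\Br'(X)$. The scheme $X$ has the \emph{resolution
property} if every quasi-coherent sheaf of finite type is a quotient
of a vector bundle. Totaro \cite[Question 1]{Tot} asked whether this
always holds when $X$ is separated. Both statements can fail for
non-separated schemes (\cite{EHKV}, \cite{Tot}). Both are true if $X$
has an ample line bundle. For the Brauer group this is a theorem of
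Gabber, with a second proof by de Jong \cite{dJ}.

Ample line bundles are lost under infinitesimal deformation. In
characteristic zero there is a square-zero thickening of the
projective plane with trivial Picard group
\cite[Exercise III.5.9]{Ha}, and a general first order deformation of
an abelian variety of dimension at least two is not projective. The
obstruction to deforming a vector bundle is additive under direct
sums, so taking multiples does not help. To our knowledge, both
questions have been open for such thickenings from dimension three on,
and the resolution property was not known even for square-zero
thickenings of $\mathbb{P}^3_{\mathbb C}$.

We settle this case of the two questions, in every dimension and over
every base. Our main result (Theorem \ref{main thm}) is the following:
\emph{if $X$ is a quasi-compact scheme and $X_{\red}$ has an ample
line bundle, then $X$ has the resolution property and
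$\Br(X)=\Br'(X)$.} Ampleness on $X_{\red}$ is essential to the proof,
and we make no claim about other separated schemes.

The first ingredient of the proof resembles a construction of
Bressler, Gorokhovsky, Nest and
Tsygan \cite{BGNT}. They proved that an Azumaya algebra on a complex
manifold has the same deformations as its center, provided that both
are deformed as algebroid stacks rather than as sheaves of algebras.
Their comparison uses exponentials $\exp(t\iota)$ of insertion
operators, which are polynomial in $t$. It leaves only one trace of
the twisting, the insertion $\iota_\theta$ of a curvature form. A
similar term arises for the simplest Morita equivalence, the tensor product
with the $N$-th power of a line bundle. Its curvature $N\theta$ is
central, so it turns a deformation $\xi$ of the variety into
$\xi+N\iota_\theta\xi$. This is the same deformation together with a
gerbe, and the gerbe depends polynomially on $N$. Thus an ample line
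bundle which does not deform still acts on the twisted sheaves for one
gerbe on $X\times\A^1$. It turns out that Serre's theorem on global
generation holds for this action. We work with a \v{C}ech form of the
construction, which makes sense over $\Z$.

The gerbe on $X\times\A^1$ is usually not torsion, and then it has no
nonzero twisted vector bundles. It does have twisted perfect
complexes. The second ingredient of the proof is a way to shorten
them. The fiber of a general map from a complex with a large free
summand in its top degree to a complex with a large free summand in
its bottom degree is one term shorter than they are. By repeating this
we reach complexes with two terms, and these suffice to produce vector
bundles on $X$.

The result has the following consequences:

1) A Brauer class on a complex projective variety contains an Azumaya
algebra which follows all deformations of the variety, as a sheaf of
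algebras, up to any prescribed order (Corollary \ref{cor:def}).

2) A noetherian scheme with quasi-projective reduction is a quotient
of a quasi-affine scheme by $GL_n$, and its $K$-theory can be computed
with vector bundles. Both follow from the resolution property
(\cite{Tot}, \cite{Gr2}).

3) Voisin \cite{Vo} showed that the resolution property fails on
general complex tori of dimension at least three. This failure does
not occur on any finite order deformation of an abelian variety
(Example \ref{ex:abelian}).

For separated surfaces the resolution property was proved by
Schr\"oer--Vezzosi \cite{SV} and Gross \cite{Gr1}, and the equality
$\Br=\Br'$ by Schr\"oer \cite{Sr} and Mathur \cite{Ma}. In higher
dimension, under mild hypotheses, both hold outside a closed subset of
codimension three (\cite{MS}, \cite{Ma}). See \cite{AHL} and
\cite{dJLS} for further discussion of the two questions.

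The work closest to ours is \cite[\S 3.2]{Ma}, which raises the
problem of passing from $X_{\red}$ to $X$ for Brauer classes. It
solves the problem for classes of order prime to the characteristic in
two cases. One is characteristic $p$, where the Frobenius map is
available. The other is that of deformations of projective surfaces,
where one has the unobstructed Azumaya algebras of de Jong \cite{dJ1}.
From \cite{dJ} we borrow the use of general maps between twisted
sheaves, and of Rumely's theorem to find such maps over $\Z$. Section
\ref{sec:twisted} consists of variants of arguments of Thomason
\cite{TT}, Lipman--Neeman \cite{LN} and Gabber \cite{Ga}.

\section{Twisted sheaves.}\label{sec:twisted}

In this section $T$ is a separated noetherian scheme of finite
dimension. A \emph{gerbe} is a $\Gm$-gerbe for the \'etale topology.
We write the group law on gerbes multiplicatively, so that the tensor
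product of a $\cg$-twisted and a $\cg'$-twisted sheaf is
$\cg\cg'$-twisted. The class of $\cg$ lies in $\Br(T)$ if and only if
there is a $\cg$-twisted vector bundle $E$ of constant positive rank
\cite[Proposition 3.1.2.1]{Li}. In that case twisted quasi-coherent
sheaves are equivalent to modules over the Azumaya algebra $\End(E)$.

Tensor products, duals and pull-backs of complexes are derived, and
$\fib(f)$ is the cone of $f$ shifted by $[-1]$. The word
\emph{locally} means: on an \'etale cover over which the gerbe has
been trivialized. A perfect complex $K$ has \emph{amplitude} $[a,b]$
if it is locally a complex of finite free modules placed in degrees
$a,\dots,b$. Equivalently, its fibers $K\otimes\kappa(x)$ have no
cohomology outside $[a,b]$. We write $K_0(T,\cg)$ for the Grothendieck
group of $\cg$-twisted perfect complexes.

We use two known theorems.

\begin{thm}\label{thm:Gabber} (\cite[Chapter II, Theorem 1]{Ga})
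A torsion gerbe on an affine scheme has a twisted vector bundle of
constant positive rank.
\end{thm}

\begin{thm}\label{thm:Thomason}
Let $\cg$ be any gerbe on $T$ and let $U\subset T$ be open. A
$\cg$-twisted perfect complex on $U$ extends to one on $T$ if and only
if its class lies in the image of $K_0(T,\cg)\to K_0(U,\cg)$.
\end{thm}

For the trivial gerbe, Theorem \ref{thm:Thomason} is
\cite[5.2.2]{TT}. In general it follows from the localization theorem
of \cite{Ne}, because twisted derived categories, with or without
supports, are compactly generated by perfect complexes (\cite{Toe},
\cite[Example 9.3]{HR}).

\begin{lemma}\label{lemma:one-sided}
Suppose that $\cg$ has a twisted vector bundle of constant positive
rank on every affine open subset of $T$. Then, for some $h$, there is
a $\cg$-twisted perfect complex of amplitude $[0,h]$ which locally has
$\co$ as a direct summand.
\end{lemma}
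\begin{proof}
Call a complex \emph{connective} if it has no cohomology sheaves in
positive degrees. We work with $\cg^{-1}$-twisted complexes. Let
$V\subset T$ be affine and open, let $W\subset V$ be open, and let $K$
be a connective perfect complex on $W$. We claim that $K\oplus K[1]$
extends to a connective perfect complex on $V$.

Identify twisted sheaves on $V$ with modules over an Azumaya algebra,
and let $Q$ be a free resolution of $\tau^{\leq0}R\Gamma(W,K)$ placed
in degrees $\leq0$. Then $Q|_W\cong K$. The complex $Q$ is the
filtered union of its finite free subcomplexes, and $K$ is compact.
Hence $Q'|_W\cong K\oplus K'$ for one such subcomplex $Q'$.

Let $f_1,\dots,f_r$ be equations for $V\setminus W$, and let $J_p$ be
the fiber of the map from $\co_V$ to the Koszul complex on
$f_1^p,\dots,f_r^p$. The complex $J_p$ is perfect and connective, it
restricts to $\co_W$, and the homotopy colimit of the $J_p^\vee$ is
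the derived direct image of $\co_W$. So for large $p$ the projector of
$Q'|_W$ onto $K'$ extends to a map $Q'\otimes J_p\to Q'$. Its cone is
connective and restricts to $K\oplus K[1]$. This proves the claim.

Now start with a $\cg^{-1}$-twisted vector bundle $E$ of positive rank
on an affine open set $U$. Adjoin the members of a finite affine cover
of $T$ one at a time, each time applying the claim and gluing. We get
a connective perfect complex on $T$ whose restriction to $U$ has $E$
as a direct summand. Let $U$ run through a finite affine cover, add
the resulting complexes, and take the dual.
\end{proof}

\begin{lemma}\label{lemma:positive rank}
Let $\cg$ be a torsion gerbe on $T$ and let $U\subset T$ be an affine
open subset. There is a $\cg$-twisted perfect complex on $T$ whose
restriction to $U$ is a vector bundle of constant positive rank.
\end{lemma}
\begin{proof}
Choose $\ell>0$ and a $\cg^\ell$-twisted line bundle on $T$, with
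class $\omega$. For $V\subset T$ open we compute in the commutative
ring $\bigoplus_{i\in\Z}K_0(V,\cg^i)_\Q$, in which $\omega$ is a unit.

A class of rank zero in $K_0(V)$ is nilpotent. Indeed, it vanishes on
the members of a finite open cover $V_1,\dots,V_r$. So it lifts to
$K$-theory with supports in each $V\setminus V_i$, and its $r$-th
power comes from $K$-theory with empty support. It follows that a
class of rank one in $K_0(V)_\Q$ has a unique $\ell$-th root of rank
one.

Consequently there is at most one class $u_V\in K_0(V,\cg)_\Q$ of rank
one with $u_V^\ell=\omega$. It exists as soon as $K_0(V,\cg)_\Q$
contains some class $x$ of rank one, since we can take
\begin{equation*}
u_V=x\cdot(x^\ell\omega^{-1})^{-1/\ell}.
\end{equation*}
By Theorem \ref{thm:Gabber} it exists when $V$ is affine.

Suppose that $u_{V'}$ and $u_{V''}$ exist. By uniqueness they agree on
$V'\cap V''$. So for a suitable $M>0$ the classes $Mu_{V'}$ and
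$Mu_{V''}$ are represented by complexes $K'$ and $K''$ with the same
class in $K_0(V'\cap V'',\cg)$. By Theorem \ref{thm:Thomason},
$K'|_{V'\cap V''}$ extends to $V''$. On the connected components of
$V''$ which miss $V'$ we take the extension to be $K''$. Gluing gives
a complex of rank $M$ on $V'\cup V''$, so $u_{V'\cup V''}$ exists. By
induction $u_T$ exists.

Let $E$ be a twisted vector bundle of constant positive rank on $U$.
The formula above gives $u_T|_U=[E]\cdot y$, where $y\in K_0(U)_\Q$
has constant positive rank. By Serre's splitting theorem \cite{Se},
every class in $K_0(U)$ of constant rank at least $\dim U$ is the
class of a vector bundle. After clearing denominators and torsion we
find a vector bundle $Q$ of constant positive rank on $U$ such that
$[E\otimes Q]$ comes from $K_0(T,\cg)$. Now apply Theorem
\ref{thm:Thomason} to $E\otimes Q$.
\end{proof}

\section{General position}

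Call a polynomial with integer coefficients \emph{primitive} if no
prime divides all of its coefficients. Let $R$ be the localization of
$\Z[z]$ at the set of primitive polynomials. Every element of $R$ is
an integer times a unit, so $R$ is a principal ideal domain whose
maximal ideals are generated by the prime numbers. The next lemma
allows us to use $R$ as one would use an infinite field.

\begin{lemma}\label{lemma:general position}
Let $T$ be a scheme of finite type over $R$ whose fibers over
$\Spec R$ have dimension at most $d$. Let $B\subset\A^n_T$ be a closed
subset whose fiber over each point $x\in T$ has codimension greater
than $d$ in $\A^n_{\kappa(x)}$. Then there is $\lambda\in R^n$ such
that the constant section $\lambda:T\to\A^n_T$ misses $B$.
\end{lemma}
\begin{proof}
The fibers of $B$ over $\Spec R$ have dimension less than $n$. So the
image $B'$ of $B$ in $\A^n_R$ does not contain the generic point of
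any fiber of $\A^n_R\to\Spec R$. Being constructible, $B'$ contains
the generic points of its closure $\overline{B'}$. Hence
$\overline{B'}\neq\A^n_R$, and no closed fiber is a component of
$\overline{B'}$. The closed fibers are prime divisors, so
$\overline{B'}$ contains none of them.

Choose generators $f_1,\dots,f_r\in\Z[z,y_1,\dots,y_n]$ of the ideal
of $\overline{B'}$. By what we have shown, no prime number divides all
of them. Therefore $f=\sum_jz^{Dj}f_j$ is primitive for large $D$. For
$D_1$ larger than the degree of $f$, the substitution $y_i=z^{D_1^i}$
keeps the monomials of $f$ distinct. It defines a point of $R^n$ at
which the value of $f$ is a unit.
\end{proof}

\begin{lemma}\label{lemma:descent}
Let $X$ be a separated scheme of finite type over $\Z$.
\begin{enumerate}
\item If $X_R$ has the resolution property, then so does $X$.
\item If a gerbe on $X$ has a twisted vector bundle of constant
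positive rank over $X_R$, then it has one over $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $M$ be a coherent sheaf on $X$ and let $E\to M_R$ be a surjection
from a vector bundle. These data are defined over $\Z[z,1/f]$ for some
primitive $f$. By a theorem of Skolem, which is a special case of the
main theorem of \cite{Ru}, a primitive polynomial takes a unit value
at some algebraic integer. This gives a homomorphism from $\Z[z,1/f]$
to the ring of integers $S$ of a number field. Pull $E$ back to $X_S$
and push it forward to $X$. Since $S$ is finite and free over $\Z$,
the result is a vector bundle. It maps onto $M\otimes_\Z S$, hence
onto $M$. The same procedure proves the second claim.
\end{proof}

\section{Azumaya algebras on thickenings.}

\subsection{}
We can now state the main result.

\begin{thm}\label{main thm}
Let $X$ be a quasi-compact scheme such that $X_{\red}$ has an ample
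line bundle. Then:
\begin{enumerate}
\item every quasi-coherent sheaf of finite type on $X$ is a quotient
of a vector bundle of finite rank;
\item $\Br(X)=\Br'(X)$.
\end{enumerate}
\end{thm}

Both parts are deduced in \ref{proof of main thm} from Theorem
\ref{main technical ingredient}, which provides the complexes with two
terms.

Until then, $X$ is a scheme of finite type over $R$, and
$\cn\subset\co_X$ is an ideal with $\cn^{w+1}=0$. We assume that the
subscheme $X_0$ defined by $\cn$ has an ample line bundle $L_0$. In
particular $X$ is separated. Put $Z=X\times\A^1$, with coordinate $t$
on the second factor, and identify $X$ with the subscheme $t=0$. The
letter $Y$ stands for either $X$ or $Z$. We fix a bound $d$ for the
dimensions of the fibers of $Z$ over $\Spec R$.

\subsection{The curvature gerbe}
Every finite subset of $X_0$ lies in an affine open set which is the
non-vanishing locus of a section of a power of $L_0$. Moreover, a
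nilpotent thickening of an affine scheme is affine. So, after
replacing $L_0$ by a power, we can choose
$s_1,\dots,s_n\in\Gamma(X_0,L_0)$ such that the open subschemes
$U_i=\{s_i\neq0\}$ of $X$ are affine and cover $X$, and each of them
contains all associated points of $X$.

Let $g_{ij}\in\co(U_i)$ be a lift of $s_j/s_i$, with $g_{ii}=1$. It is
not a zero divisor, and it is invertible exactly on $U_i\cap U_j$. The
failure of these functions to define a line bundle is measured by the
cocycle
\begin{equation*}
c_{ijk}=g_{ij}\,g_{jk}\,g_{ik}^{-1}\in1+\cn .
\end{equation*}

Put $q=w!$. For a section $a$ of $1+\cn$ and a variable $v$, define
\begin{equation}\label{eq:power}
a^{[v]}=\sum_{j=0}^{w}\binom{qv}{j}(a-1)^j .
\end{equation}
The binomial coefficients here belong to $\Z[v]$. For every integer
$N$ we have $a^{[N]}=a^{qN}$. We also have
\[
(ab)^{[v]}=a^{[v]}b^{[v]},\qquad a^{[v+v']}=a^{[v]}a^{[v']}.
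\]
Indeed, it is enough to check these polynomial identities over the
torsion-free ring $\Z[a,b]/(a-1,b-1)^{w+1}$, and there they hold for
all integer values of $v$ and $v'$.

Hence, for any function $v$ on a scheme over $X$, the cocycle
$c^{[v]}$ defines a gerbe $\cc^v$, and $\cc^{v+v'}=\cc^v\cc^{v'}$. A
$\cc^v$-twisted sheaf is a collection of sheaves $M_i$ on the
preimages of the $U_i$, with isomorphisms $\phi_{ij}:M_j\to M_i$ on
the overlaps such that
$\phi_{ij}\phi_{jk}=c_{ijk}^{[v]}\phi_{ik}$. Taking $M_i=\co$ and
$\phi_{ij}=g_{ij}^q$ we get a $\cc^1$-twisted line bundle $L$ on $X$,
which restricts to $L_0^q$. Its power $L^N$ is $\cc^N$-twisted.

\begin{remark}
If $X$ is a first order deformation of a smooth variety, then
$c^{[v]}=1+qv(c-1)$. Up to sign, $c-1$ represents the contraction of
the Kodaira--Spencer class with the first Chern class of $L_0$. This
is the curvature insertion described in the introduction.
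\end{remark}

\begin{lemma}\label{lemma:affine}
Let $\alpha$ be a torsion gerbe on $X$, let $T$ be an affine scheme
over $X$, and let $v\in\co(T)$. Then the gerbe $\alpha\cc^v$ on $T$
has a twisted vector bundle of constant positive rank.
\end{lemma}
\begin{proof}
The preimages of the $U_i$ form an affine cover of $T$. The sheaf
$1+\cn\co_T$ has a finite filtration with quasi-coherent quotients, so
its higher \v{C}ech cohomology for this cover vanishes. Thus $\cc^v$
is trivial on $T$, and Theorem \ref{thm:Gabber} applies.
\end{proof}

For a torsion gerbe $\alpha$ on $X$, an \emph{$\alpha$-complex} on $Y$
will mean a perfect complex twisted by $\alpha\cc^t$. For $Y=X$ this
is just an $\alpha$-twisted perfect complex. Taking the dual and then
pulling back along $t\mapsto-t$ turns an $\alpha$-complex of amplitude
$[a,b]$ into an $\alpha^{-1}$-complex of amplitude $[-b,-a]$. We call
this operation \emph{dualizing}.

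From now on $v$ is the coordinate on the last factor of $Y\times\A^1$,
and $\epsilon_N:Y\to Y\times\A^1$ is the section $v=N$. For an
$\alpha$-complex $C$ on $Z$, let $\widetilde C$ be its pull-back along
\[
Y\times\A^1\to Z,\qquad (x,t,v)\mapsto(x,t-v).
\]
It is twisted by $\alpha\cc^{t-v}$. Therefore
\begin{equation}\label{eq:twist}
C_N=\epsilon_N^*\widetilde C\otimes L^N
\end{equation}
is an $\alpha$-complex on $Y$ for every integer $N$. The complexes
$C_N$ are our substitute for the twists of $C$ by the powers of an
ample line bundle.

\subsection{Global sections}
Let $H$ be a bounded complex of $\cc^{-v}$-twisted sheaves on
$Y\times\A^1$ with coherent cohomology. Then
$H_N=\epsilon_N^*H\otimes L^N$ is an untwisted complex on $Y$. Let
$I_N(H)$ be the image of the specialization map
\[
\bigl(\ch^0(H)/(v-N)\ch^0(H)\bigr)\otimes L^N\to\ch^0(H_N).
\]

\begin{prop}\label{prop:Serre}
For all large $N$ there are finitely many classes in $H^0(Y,H_N)$
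whose images in $\ch^0(H_N)$ lie in $I_N(H)$ and generate it.
\end{prop}
\begin{proof}
Let $W_i$ be the preimage of $U_i$ in $Y\times\A^1$. Fix an index $k$,
and let $\rho:W_k\to Y\times\A^1$ be the inclusion, which is an affine
morphism. The components $\Lambda_i=\co$ and the gluing maps
$\phi_{ij}=c_{ijk}^{[v]}$ define a $\cc^v$-twisted line bundle
$\Lambda$ on $W_k$. Since $g_{ik}c_{ijk}=g_{ij}g_{jk}$, multiplication
by $g_{ik}^{qN}$ on the $i$-th component is an isomorphism
\begin{equation}\label{eq:specialization}
\epsilon_N^*\Lambda\to L^N\quad\text{over }U_k .
\end{equation}

The twisted sheaf $\rho_*\Lambda$ has components
$\co_{W_i}[g_{ik}^{-1}]$. It is the union of an increasing sequence of
coherent twisted subsheaves. By the projection formula,
\[
H^0(W_k,H\otimes\Lambda)=H^0(Y\times\A^1,H\otimes\rho_*\Lambda),
\]
and the left hand side is a finitely generated $\co(W_k)$-module.
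Tensor products and cohomology commute with homotopy colimits. So we
can choose generators $\sigma_1,\dots,\sigma_r$ of this module and
lift them to classes
$\overline\sigma_j\in H^0(Y\times\A^1,H\otimes\overline\Lambda)$, for
one coherent twisted subsheaf $\overline\Lambda\subset\rho_*\Lambda$.
Choose $p$ such that $\overline\Lambda_i\subset g_{ik}^{-p}\co_{W_i}$
for all $i$. Note that $p$ does not depend on $N$.

Suppose that $qN\geq p$. Multiplication by $g_{ik}^{qN}$ maps
$\overline\Lambda_i$ to $\co_{W_i}$. Following it by the substitution
$v=N$ we get a morphism of twisted sheaves
\[
\overline\Lambda\to\epsilon_{N*}L^N .
\]
Indeed, since $g_{ik}$ is not a zero divisor, compatibility with the
gluing maps can be checked over $U_k$, where it follows from
\eqref{eq:specialization}. This morphism sends $\overline\sigma_j$ to
a class in $H^0(Y,H_N)$. Over $U_i$ that class is the specialization
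of $g_{ik}^{qN}\overline\sigma_j\in H^0(W_i,H_i)$, where $H_i$ is the
$i$-th component of $H$. So its image lies in $I_N(H)$. Over $U_k$ it
is the specialization of $\sigma_j$, so these images generate $I_N(H)$
there. It remains to let $k$ vary.
\end{proof}

\subsection{Almost free complexes}
Let $J$ be one of the sets $\{0\}$, $\{0,1\}$, $\{-1,0\}$.

\begin{definition}\label{def:free}
A sequence $(K_m)$ of $\alpha$-complexes on $Y$, defined for all large
$m$, is \emph{$J$-free of amplitude $[a,b]$} if all $K_m$ have
amplitude $[a,b]$ and there is an integer $e$, independent of $m$,
with the following property. Locally,
\begin{equation}\label{eq:decomposition}
K_m\cong F\oplus K',\qquad F=\bigoplus_{i\in J}F^i[-i],
\end{equation}
where each $F^i$ is free of rank at least $m-e$, and $K'$ is a complex
of free modules whose ranks add up to at most $e$.
\end{definition}

Dualizing turns a $J$-free sequence into a $(-J)$-free sequence.

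\begin{lemma}\label{lemma:existence}
For every torsion gerbe $\alpha$ on $X$ there exist a $\{0,1\}$-free
sequence of $\alpha$-complexes on $Z$ and a $\{0\}$-free sequence of
$\alpha$-complexes on $X$, each of some finite amplitude.
\end{lemma}
\begin{proof}
Let $y_1,\dots,y_n$ be coordinates on $\A^n$, and let
$U\subset X\times\A^n$ be the open subscheme where $\sum y_is_i$ does
not vanish. The morphism $X_0\to\mathbb{P}^{n-1}_R$ given by the $s_i$
is affine, because the $U_i$ are affine. The complement of the
universal hyperplane in $\mathbb{P}_R^{n-1}\times\A^n$ is affine. It
follows that $U$ is affine.

If $Y=Z$, Lemma \ref{lemma:affine} gives an $\alpha\cc^t$-twisted
vector bundle $E$ of positive rank on $U\times\A^1$. The complex
$E\oplus E[-1]$ has class zero. By Theorem \ref{thm:Thomason} it
extends to a twisted perfect complex $\mathcal K$ on $Z\times\A^n$. If
$Y=X$, Lemma \ref{lemma:positive rank} gives an $\alpha$-twisted
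perfect complex $\mathcal K$ on $X\times\A^n$ whose restriction to $U$
is a vector bundle of positive rank. In both cases quasi-compactness
shows that $\mathcal K$ has finite amplitude and is locally a free
complex of total rank at most $e_0$, for some $e_0\geq1$.

Consider $m$-tuples of linear combinations of the $s_i$. At a given
point of $X_0$, the tuples in which more than $d$ members vanish form
a closed set of codimension greater than $d$. By Lemma
\ref{lemma:general position} there are
$\lambda_1,\dots,\lambda_m\in R^n$ such that, for every $x\in X$, all
but at most $d$ of the points $(x,\lambda_j)$ lie in $U$. Then
\[
K_m=\bigoplus_{j=1}^m\mathcal K|_{Y\times\{\lambda_j\}}
\]
satisfies Definition \ref{def:free} with $e=de_0$.
\end{proof}

\subsection{Reduction of the amplitude}

\begin{prop}\label{prop:shortening}
Suppose given a $J$-free sequence $(K_m)$ of $\alpha$-complexes on $Y$
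of amplitude $[a,b]$, with $a<\min J$. Suppose also given an
$\alpha$-complex $C$ on $Z$ of amplitude $[a,b']$ which locally has
$\co[-a]$ as a direct summand.
\begin{enumerate}
\item There is a $J$-free sequence of $\alpha$-complexes on $Y$ of
amplitude $[a+1,\max(b,b'+1)]$.
\item If $b=b'=0$, there is one of amplitude $[a+1,0]$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $e$ be as in Definition \ref{def:free}. Replacing $C$ by a direct
sum of copies, we may assume that it locally has $\co^{e+d}[-a]$ as a
direct summand. Choose $e_1$ such that $\widetilde C$ is locally a
free complex of total rank at most $e_1$, and such that each sheaf
$\ch^i(\widetilde C)$ is locally generated by $e_1$ sections. Let
$I^i_N\subset\ch^i(C_N)$ be the image of $\ch^i(\widetilde C)$ under
specialization at $v=N$ and tensoring with $L^N$. The bound $e_1$
applies to $C_N$ and to $I_N^i$ for every $N$. It does not depend on
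$m$.

Fix $m\geq e+e_1+d$ and write $K=K_m$. Apply Proposition
\ref{prop:Serre} to $H=K^\vee\otimes\widetilde C$, where $K$ is pulled
back to $Y\times\A^1$ by the projection. We get an integer $N$ and
morphisms $f_1,\dots,f_r:K\to C_N$ which lie in $I_N(H)$ and generate
it. Let $Y'\to Y$ be an \'etale cover of finite type on which the
gerbe is trivial and \eqref{eq:decomposition} holds. We claim that
some combination $f=\sum\lambda_jf_j$ with $\lambda\in R^r$ has the
following properties at every point $x\in Y'$:
\begin{itemize}
\item[(A)] the map $H^a(K\otimes\kappa(x))\to H^a(C_N\otimes\kappa(x))$
is injective;
\item[(B)] for each $i\in J$, the map $F^i\to\ch^i(C_N)$ has image
$I^i_N$ near $x$.
\end{itemize}

Consider (B) first. Over $Y'$ the complex $H$ has
$(F^i)^\vee\otimes\widetilde C[i]$ as a direct summand. So the
restrictions of the $f_j$ to $F^i$ take values in $I_N^i$ and generate
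$\shHom(F^i,I^i_N)$. Hence (B) fails on a closed subset of
$\A^r_{Y'}$, the support of a cokernel. Moreover, the linear map
\[
\kappa(x)^r\to\Hom\bigl(F^i\otimes\kappa(x),\,I^i_N\otimes\kappa(x)\bigr)
\]
is onto. In its target the non-surjective homomorphisms have
codimension at least $(m-e)-e_1+1>d$.

Condition (A) says that $H^a(\fib(f)\otimes\kappa(x))=0$, so it also
fails on a closed subset of $\A^r_{Y'}$. To bound its codimension over
$x$, pass to the strict henselization of $Y\times\A^1$ at $(x,N)$,
with residue field $\kappa$. There $\widetilde C$ has the direct
summand $\co^{e+d}[-a]$. The minimal free model of $K$ has no terms
below degree $a$, so every homomorphism from its term of degree $a$ to
$\co^{e+d}$ is a map of complexes. Such a map is a germ of $\ch^0(H)$,
and it specializes to a germ of $I_N(H)$. It follows that the linear
map
\[
\kappa^r\to\Hom\bigl(H^a(K\otimes\kappa),\,\kappa^{e+d}\bigr),
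\]
given by the $f_j$ and the projection to that summand, is onto. Since
$a\notin J$, we have $\dim H^a(K\otimes\kappa)\leq e$. So the
non-injective homomorphisms have codimension at least $d+1$.

The claim now follows from Lemma \ref{lemma:general position}, applied
to $T=Y'$. Put $K_m^+=\fib(f)$. By (A) and the long exact sequence of
the fibers, $K_m^+$ has amplitude $[a+1,\max(b,b'+1)]$. Suppose that
$b=b'=0$. The top cohomology sheaf commutes with pull-back, so
$I^0_N=\ch^0(C_N)$. As $0\in J$, condition (B) shows that $f$ is
surjective on $H^0$ of every fiber. In this case $K^+_m$ has amplitude
$[a+1,0]$.

It remains to check that $(K_m^+)$ is $J$-free. Work on a small affine
neighborhood of a point of $Y'$. By (B) and Nakayama's lemma, the
images of some $e_1$ of the basis vectors of $F^i$ generate $I_N^i$.
Subtracting combinations of these from the remaining basis vectors, we
arrange that the latter map to zero in $\ch^i(C_N)$. On an affine
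scheme a morphism $\co[-i]\to C_N$ is determined by the corresponding
section of $\ch^i(C_N)$. Thus $F=F_1\oplus F_2$, where $f|_{F_1}=0$
and $\rk F_2^i=e_1$ for $i\in J$. Therefore
\[
K_m^+\cong F_1\oplus\fib(F_2\oplus K'\to C_N).
\]
This is a decomposition \eqref{eq:decomposition} with the constant
$e+3e_1$, which is independent of $m$.
\end{proof}

\subsection{The main technical ingredient}
Proposition \ref{prop:shortening} shortens one sequence with the help
of a single complex. That complex can be taken from the dual sequence,
so the two sequences can be used to shorten each other.

\begin{thm}\label{main technical ingredient}
For every torsion gerbe $\alpha$ on $X$ there is an $\alpha$-complex
on $Z$ of amplitude $[0,1]$ which locally has $\co$ as a direct
summand.
\end{thm}
\begin{proof}
Let $(S_h)$ be the following statement: for both $\beta=\alpha$ and
$\beta=\alpha^{-1}$ there is a $\{0,1\}$-free sequence of
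$\beta$-complexes on $Z$ of amplitude $[0,h]$.

By Lemma \ref{lemma:existence} there is a $\{0,1\}$-free sequence of
$\beta$-complexes of some amplitude $[a,b]$. By Lemmas
\ref{lemma:one-sided} and \ref{lemma:affine} there is a
$\beta$-complex $P$ on $Z$, with amplitude in non-negative degrees,
which locally has $\co$ as a direct summand. As long as $a<0$, we can
raise $a$ by one using Proposition \ref{prop:shortening}(1) with
$C=P[-a]$. This proves $(S_h)$ for some $h\geq1$.

Assume $(S_h)$ with $h\geq2$. Dualizing the sequence for $\beta^{-1}$
gives a $\{-1,0\}$-free sequence of $\beta$-complexes of amplitude
$[-h,0]$. Let $C$ be a sufficiently late term of the sequence for
$\beta$, shifted by $[h]$. It has amplitude $[-h,0]$ and locally has
$\co[h]$ as a direct summand. Since $-h<-1$, Proposition
\ref{prop:shortening}(2) gives a $\{-1,0\}$-free sequence of
$\beta$-complexes of amplitude $[1-h,0]$. Doing this for both values
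of $\beta$ and dualizing again, we obtain $(S_{h-1})$.

Hence $(S_1)$ holds, and any sufficiently late term of the sequence
for $\alpha$ has the required properties.
\end{proof}

\subsection{The proof of Theorem \ref{main thm}}
\label{proof of main thm}
Suppose first that $X$ is of finite type over $R$, as above, and take
$Y=X$.

\emph{The resolution property.} Let $M$ be a coherent sheaf on $X$.
Let $C$ be given by Theorem \ref{main technical ingredient} for the
trivial gerbe $\alpha$. Then each $C_N$ is an untwisted perfect
complex on $X$ of amplitude $[0,1]$. Choose $N$ so large that
Proposition \ref{prop:Serre} holds both for $\widetilde C\otimes M$
and for $\widetilde C[1]$.

For $H=\widetilde C\otimes M$ we have
$\ch^0(H_N)=\shHom(\ch^0(C_N^\vee),M)$. A local direct summand $\co$
of $\widetilde C$ gives a local split surjection $C_N^\vee\to\co$, and
$I_N(H)$ contains its composition with every local map $\co\to M$.
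Hence the global classes provided by Proposition \ref{prop:Serre}
define a surjection
\[
\ch^0(C_N^\vee)^{\oplus k}\to M .
\]

For $H=\widetilde C[1]$ we have $I_N(H)=\ch^1(C_N)$. So there is a
morphism $\co^r[-1]\to C_N$ which is surjective on $H^1$ of every
fiber. Its cone $E$ has amplitude $[0,0]$, that is, $E$ is a vector
bundle. The dual triangle
\[
\co^r\to E^\vee\to C_N^\vee\to\co^r[1]
\]
shows that $E^\vee$ maps onto $\ch^0(C_N^\vee)$. Therefore $M$ is a
quotient of $(E^\vee)^{\oplus k}$.

\emph{The Brauer group.} Let $\alpha$ be a torsion gerbe on $X$. Let
$C$ and $C'$ be the complexes given by Theorem
\ref{main technical ingredient} for $\alpha$ and for $\alpha^{-1}$.
Lemma \ref{lemma:existence} gives a $\{0\}$-free sequence of
$\alpha^{-1}$-complexes on $X$. Applying Proposition
\ref{prop:shortening}(1) repeatedly with shifts of $C'$, we may assume
that its amplitude is $[0,h]$. Its dual is a $\{0\}$-free sequence of
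$\alpha$-complexes of amplitude $[-h,0]$.

If $h\geq1$, then $C[h]$ has amplitude $[-h,0]$, and Proposition
\ref{prop:shortening}(2) replaces $h$ by $h-1$. In the end we get a
$\{0\}$-free sequence of amplitude $[0,0]$. Its late terms are
$\alpha$-twisted vector bundles of everywhere positive rank. Taking
multiples on the connected components makes the rank constant. So the
class of $\alpha$ lies in $\Br(X)$.

\emph{The general case.} If $X$ is of finite type over $\Z$, the above
applies to $X_R$, and Lemma \ref{lemma:descent} proves the theorem for
$X$.

An arbitrary $X$ as in the theorem is separated, because $X_{\red}$
is. By noetherian approximation \cite[Appendix C]{TT}, it is the limit
of a cofiltered system of schemes $X_\nu$ of finite type over $\Z$,
with affine transition maps. Then $X_{\red}$ is the limit of the
$(X_\nu)_{\red}$. By the same reference, its ample line bundle
descends to an ample line bundle on $(X_\nu)_{\red}$ for all large
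$\nu$. So the theorem holds for these $X_\nu$.

Every torsion class in $H^2_{\mathrm{\acute{e}t}}(X,\Gm)$ comes from a
torsion class on one of them, which proves (2). For (1), let
$\pi:X\to X_\nu$ be the projection, and let $M$ be a quasi-coherent
sheaf of finite type on $X$. Since $\pi$ is affine, $\pi^*\pi_*M$ maps
onto $M$. Hence so does $\pi^*M'$, for some coherent subsheaf $M'$ of
$\pi_*M$. As $M'$ is a quotient of a vector bundle, so is $M$. \qed

\section{Deformations of projective varieties}

Let $X_0$ be a projective scheme over a field $k$. By a
\emph{deformation of order $n$} we mean a flat deformation of $X_0$
over a local Artin $k$-algebra with residue field $k$ whose maximal
ideal satisfies $\mathfrak m^{n+1}=0$. No line bundle on $X_0$ is
required to deform with it.

\begin{cor}\label{cor:def}
Fix $n\geq1$.
\begin{enumerate}
\item Every class in $\Br(X_0)$ whose order is invertible in $k$
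contains an Azumaya algebra which extends, as an Azumaya algebra, to
all deformations of $X_0$ of order $n$.
\item Every coherent sheaf on $X_0$ is a quotient of a vector bundle
which extends to all deformations of $X_0$ of order $n$.
\end{enumerate}
\end{cor}
\begin{proof}
By \cite{Sch}, the scheme $X_0$ has a versal formal deformation. Let
$X$ be its truncation of order $n$. Every deformation of order $n$ is
a pull-back of $X$, and Theorem \ref{main thm} applies to $X$.

A Brauer class of order $\ell$ invertible in $k$ lifts to
$H^2_{\mathrm{\acute{e}t}}(X_0,\mu_\ell)$, and this group equals
$H^2_{\mathrm{\acute{e}t}}(X,\mu_\ell)$. So the class is the
restriction of an element of $\Br'(X)$. Represent that element by an
Azumaya algebra $\ca$ on $X$. Then $\ca|_{X_0}$ is as required in (1).

For (2), regard the given sheaf as a sheaf on $X$, write it as a
quotient of a vector bundle on $X$, and restrict to $X_0$.
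\end{proof}

\begin{example}\label{ex:abelian}
Let $X_0$ be a complex abelian variety of dimension at least three,
and let $X$ be its versal deformation of order $n\geq1$. If a line
bundle on $X_0$ extends to $X$, then its first Chern class is killed
by contraction with every element of $H^1(X_0,T_{X_0})$, and so it is
zero. Thus all line bundles on $X$ are numerically trivial.
Nevertheless $X$ has the resolution property and $\Br(X)=\Br'(X)$. The
bundles constructed above depend on $n$, and we do not assert that
they extend to all orders. In particular there is no conflict with the
theorem of \cite{Vo} on the nearby non-algebraic tori.
\end{example}

\end{document}
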